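\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\supp}{\mathsf{supp}}
\newcommand{\swap}{\mathsf{swap}}
\newcommand{\BL}{\mathsf{BL}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Optimal Exponent in the Inverse Theorem\\ for 3-Wise Correlations}
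\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal exponent in the inverse theorem for $3$-wise correlations, for every pairwise-connected distribution $\mu$. Let $f,g,h$ be $1$-bounded functions with
\[ \Big|\E_{(x,y,z)\sim\mu^{\otimes n}}[f(x)g(y)h(z)]\Big|\ge\eps. \]
Bhangale, Khot, Liu and Minzer proved that $f$ has correlation $\exp(-\exp(\eps^{-O(1)}))$ with a product function times a function of degree $\exp(\eps^{-O(1)})$. We obtain correlation $\frac12\eps^{\kappa+\eta}$ with degree $O(\eta^{-6}\log(2/\eps))$ for every $\eta\in(0,1]$, and hence correlation $\eps^\kappa/6$ with polylogarithmic degree. The number $\kappa=\kappa(\mu)\ge1$ is read off from the Brascamp--Lieb inequalities satisfied by one copy of $\mu$.

Whenever $\mu$ admits an Abelian embedding, no smaller exponent is possible, however large a degree is allowed. Every real number $\kappa\ge1$ occurs, so no exponent works for all distributions. We have $\kappa=1$ for rainbow coloring, and $\kappa=\Omega(p^2)$ for restricted $3$-APs over $\mathbb F_p$.
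\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $\mu$ be a distribution over a product $\Sigma\times\Gamma\times\Phi$ of finite alphabets. The work of Bhangale, Khot and Minzer on satisfiable constraint satisfaction problems \cite{BKM1,BKM2,BKM3,BKM4} leads to the following question. Suppose that complex-valued $1$-bounded functions $f,g,h$ satisfy
\begin{equation}\label{eq:main}
|\Lambda(f,g,h)|\ge\eps,\qquad\text{where}\quad \Lambda(f,g,h):=\E_{(x,y,z)\sim\mu^{\otimes n}}[f(x)g(y)h(z)].
\end{equation}
Which structured functions must $f$ correlate with, and how strongly? The answer should not depend on $n$. We study the second half of this question for the following class of distributions.

\begin{definition}
The distribution $\mu$ is \emph{pairwise-connected} if the support of each of $\mu_{xy},\mu_{xz},\mu_{yz}$ is a connected bipartite graph on the corresponding two alphabets.
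\end{definition}

Solutions to \eqref{eq:main} come from low-degree functions and from characters.

\begin{definition}
A \emph{character} of $\mu$ is a triple $\chi=(\chi_\Sigma,\chi_\Gamma,\chi_\Phi)$ of unimodular functions on the three alphabets, such that $\chi_\Sigma(x)\chi_\Gamma(y)\chi_\Phi(z)=1$ on $\supp(\mu)$. The characters form a compact group $\cG$. We say that $\mu$ \emph{admits an Abelian embedding} if some character is not constant. For $\chi\in\cG^n$ we write $\chi_\Sigma(x)=\prod_i\chi_{i,\Sigma}(x_i)$, and similarly for $\Gamma$ and $\Phi$.
\end{definition}

Mossel \cite{Mos10} showed that under a stronger connectivity assumption, only the low-degree part of $f$ matters. This was extended to distributions without Abelian embeddings in \cite{BKM2}. The paper \cite{BKM4} treats the case in which $\cG$ is finite modulo constants. Finally, Bhangale, Khot, Liu and Minzer \cite[Theorem 1]{BKLM} handled all pairwise-connected $\mu$. They showed that \eqref{eq:main} implies $|\ip f{L\cdot P}|\ge\delta$ for a unimodular product function $P(x)=\prod_iP_i(x_i)$ and a function $L$ of degree at most $d$ with $\|L\|_2\le1$, where
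\[ d=\exp(\eps^{-O(1)}),\qquad \delta=\exp(-\exp(\eps^{-O(1)})). \]
They left open whether $\delta$ can be polynomial in $\eps$. See \cite{Min26} for a survey.

\paragraph{The issue of common randomness:} for ordinary $3$-APs in $\mathbb F_p^n$, Parseval's identity gives $\delta=\eps$. Once $x,y,z$ are pairwise correlated, there is an obstruction to such a bound. Take $M$ characters that are far apart. Let each of $f,g,h$ use one part of its input to select one of them, and evaluate it on the other part. Then $\Lambda(f,g,h)$ is about the probability that the three selections agree, which can be much larger than $M^{-1/2}$. On the other hand, if the selection is balanced then $\delta$ is at most about $M^{-1/2}$. We show that a weighted form of this construction is extremal.

\subsection{Main Results}

We write $\mu_1,\mu_2,\mu_3$ for the marginals of $\mu$.

\begin{definition}\label{def:kappa}
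The \emph{Brascamp--Lieb region} $\BL(\mu)$ is the set of $s\in[0,1]^3$ such that all positive functions $\phi_1,\phi_2,\phi_3$ on $\Sigma,\Gamma,\Phi$ satisfy
\begin{equation}\label{eq:BL}
\E_\mu[\phi_1(x)^{s_1}\phi_2(y)^{s_2}\phi_3(z)^{s_3}]\le\prod_{i=1}^3(\E_{\mu_i}\phi_i)^{s_i}.
\end{equation}
We set
\[ \gamma(\mu)=\max\big\{s_1+s_2+s_3-1:\ s\in\BL(\mu)\cap[0,\tfrac12]^3\big\},\qquad \kappa(\mu)=\frac1{2\gamma(\mu)}. \]
\end{definition}

If $\mu$ is pairwise-connected and its atoms have probability at least $\alpha$, then $1\le\kappa(\mu)\le O_\alpha(1)$; see \eqref{eq:22q}.

\subsubsection{The Global Inverse Theorem}

\begin{theorem}\label{thm:main}
Let $\mu$ be a pairwise-connected distribution whose atoms have probability at least $\alpha$, and let $\kappa=\kappa(\mu)$. Let $f,g,h$ be $1$-bounded with $|\Lambda(f,g,h)|\ge\eps>0$, and let $\eta\in(0,1]$. Then there are $\chi\in\cG^n$ and $L\colon\Sigma^n\to\bbC$ with $\|L\|_2\le1$ such that
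\[ \deg L\le O_\alpha\big(\eta^{-6}\log(2/\eps)\big)\qquad\text{and}\qquad |\ip f{L\cdot\chi_\Sigma}|\ge\tfrac12\,\eps^{\kappa+\eta}. \]
In particular, the choice $\eta=1/\log(e/\eps)$ gives correlation $\eps^\kappa/6$ with degree $O_\alpha(\log^7(2/\eps))$.
\end{theorem}

Note that the product function here is a character. We deduce Theorem~\ref{thm:main} from an inequality for the noise operator $T_\rho$.

\begin{theorem}\label{thm:noise}
For $\mu$ and $\eta$ as in Theorem~\ref{thm:main}, there is $\tau=\Omega_\alpha(\eta^6)$ such that for all $n$ and all $1$-bounded $f,g,h$,
\[ \max_{\chi\in\cG^n}\|T_{1-\tau}(f\,\overline{\chi_\Sigma})\|_2\ \ge\ |\Lambda(f,g,h)|^{\kappa+\eta}. \]
\end{theorem}

This is also a local inverse theorem. By \eqref{eq:restr} below, the square of the left side is the mean squared correlation of a random restriction of $f$ with one fixed character. The fraction of live coordinates is independent of $\eps$.

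\subsubsection{Matching Examples}

\begin{theorem}\label{thm:lower}
Let $\mu$ be pairwise-connected. Below, $P$ ranges over all unimodular product functions, and $L$ over all functions of degree at most $d$ with $\|L\|_2\le1$.
\begin{enumerate}
\item Suppose that $\mu$ admits an Abelian embedding, and let $0<\kappa'<\kappa(\mu)$. For every sufficiently small $\eps$ and \emph{every} $d$, there are $n$ and $1$-bounded $f,g,h$ satisfying \eqref{eq:main} with $\sup_{L,P}|\ip f{LP}|\le\eps^{\kappa'}$.
\item Suppose that $x$ and $y$ are not independent under $\mu$. There is $c_\mu>0$ such that for all $\eps,\delta\in(0,1)$ and $d\le c_\mu\log(1/\eps)-1$, there are $n$ and $1$-bounded $f,g,h$ satisfying \eqref{eq:main} with $\sup_{L,P}|\ip f{LP}|\le\delta$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $\mu$ has no Abelian embedding, then Corollary~\ref{cor:decomp} gives $\delta=\eps/2$ with $d=O_\alpha(\log(2/\eps))$. The constant functions $f=\eps$, $g=h=1$ show that the exponent $1$ is optimal there. Thus the optimal exponent is determined for every pairwise-connected $\mu$. If $\mu$ has an embedding and $\kappa>1$, then Theorem~\ref{thm:noise} fails with $\eta=0$ for every $\tau>0$; see Section~\ref{sec:lowerexp}.
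\end{remark}

\subsection{Applications}

The exponent depends on a single copy of $\mu$, and can be computed or bounded for specific distributions. The rainbow coloring and restricted $3$-AP distributions below are two of the motivating examples in \cite{BKLM}.

\begin{theorem}\label{thm:examples}
The following hold.
\begin{enumerate}
\item $\kappa(\mu)=1$ if two of $x,y,z$ are independent. The same holds if $\mu$ is uniform over the six permutations of $(1,2,3)$.
\item If $p$ is an odd prime and $\mu$ is uniform over $\{(x,x+a,x+2a):x\in\mathbb F_p,\ a\in\{0,1\}\}$, then $\kappa(\mu)\ge p^2/(2\pi^2)$.
\item Every real number that is at least $1$ equals $\kappa(\mu)$ for some pairwise-connected $\mu$, over alphabets of size $4$, that admits an Abelian embedding.
\end{enumerate}
\end{theorem}

\subsection{The Swap Norm}

The first stage of the proof uses the swap norm of \cite{BKLM}. For $f\in L^2(\Sigma^n)$, let
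\[ \swap(f)=\|\mathsf S^{\otimes n}(f\otimes f)\|_2^2, \]
where $\mathsf S$ projects $L^2(\Sigma)^{\otimes2}$ onto the symmetric tensors. For a unit vector $f$, this is the acceptance probability of the product test of Harrow and Montanaro \cite{HM13}.

A \emph{product vector} is a function $P=\prod_iP_i(x_i)$ with $\|P_i\|_2=1$ for all $i$. Let $Q_{P_i}=I-P_iP_i^*$ act on coordinate $i$, and let $N_P=\sum_iQ_{P_i}$. If $P$ is unimodular, then the $d$-eigenspace of $N_P$ consists of the functions $L\cdot P$ with $L$ homogeneous of degree $d$.

\begin{theorem}\label{thm:swap}
Let $m=|\Sigma|$ and $\|f\|_2=1$. There is a product vector $P$ with
\[ \big\langle(1-\tfrac1{12m})^{N_P}f,\,f\big\rangle\ge\swap(f)^{O_m(1)}. \]
\end{theorem}

\subsection{Related and Future Works}

\paragraph{Related works:} Section~\ref{sec:poly} follows the plan of \cite{BKLM}, which builds on \cite{BKM1,BKM3,BKM4}: path tricks, the swap norm, short lists, and a direct product test. The overlap of a state with product states has been related to the two-copy product test in \cite{HM13,BJW26}, and to its many-copy version in \cite{BHN26}. Theorem~\ref{thm:swap} also covers small acceptance probabilities, where that overlap can tend to zero. Decompositions into characters times low-degree functions, with weaker bounds, are used in \cite{BKLM26}.

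The link between hypercontractivity and agreeing on a random string without communication is due to Bogdanov and Mossel \cite{BM11}. See \cite{LCCV16} for Brascamp--Lieb inequalities in this context. These works are behind Definition~\ref{def:kappa} and the first part of Theorem~\ref{thm:lower}.

\paragraph{Future works:} our upper and lower bounds on the correlation agree up to a factor $\eps^{o(1)}$. We do not know whether degree $O_\mu(\log(2/\eps))$ and correlation $\Omega_\mu(\eps^\kappa)$ can be achieved together when arbitrary product functions are allowed. We have not optimized the powers $6$ and $7$ in Theorem~\ref{thm:main}.

\subsection{Preliminaries}

\paragraph{General notation.} Norms, inner products, degrees and noise operators refer to the marginals of $\mu^{\otimes n}$. Thus $T_\rho$ multiplies the Efron--Stein component $f^{=A}$ by $\rho^{|A|}$. A norm without a subscript is an $L^2$ norm or an operator norm. We write $S\sim_t[n]$ for a set containing each coordinate independently with probability $t$. Through Section~\ref{sec:main}, the constants $c,C>0$ and all implicit constants depend only on $\alpha$. The alphabets have size at most $1/\alpha$.

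\paragraph{Hypercontractivity.} By \cite[Chapter 10]{O14}, for $q\ge2$ and $0\le\rho\le\sqrt{\alpha/q}$,
\begin{equation}\label{eq:hyp}
\|T_\rho f\|_q\le\|f\|_2,\qquad\|T_\rho f\|_2\le\|f\|_{q/(q-1)}.
\end{equation}
Inequalities for non-negative multilinear forms, such as \eqref{eq:BL}, pass to product spaces by applying them to one coordinate at a time. The next lemma goes back to Ahlswede and G\'acs \cite{AG76}.

\begin{lemma}\label{lem:pair}
Let $(x,y)$ have connected support and atoms of probability at least $\alpha$. There is $p=p(\alpha)\in(1,2)$ such that $\E|f(x)g(y)|\le\|f\|_p\|g\|_p$ on every power of this distribution.
\end{lemma}
\begin{proof}
It suffices to take $n=1$ and $f,g\ge0$ with $\|f\|=\|g\|=1$. By connectivity, $\E fg=1-\frac12\E(f-g)^2\le1-c(\Var f+\Var g)$. By Jensen's inequality, $\E f^p\ge\exp(-(2-p)\E f^2\log f)$, and $\E f^2\log f\le\Var(f^2)\le C\,\Var f$. The same holds for $g$. Take $p$ close to $2$.
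\end{proof}

By duality and Jensen's inequality, $f\mapsto\E[f(x)\mid y]$ is then a contraction from $L^r$ to $L^{r/(p-1)}$ for every $r\ge2$. Also $\|f(x)g(y)\|_{2/p}\le\|f\|_2\|g\|_2$. So for the constant $q_0=2/(2-p)$,
\begin{equation}\label{eq:22q}
|\Lambda(f,g,h)|\le\|f\|_2\|g\|_2\|h\|_{q_0},
\end{equation}
and likewise with the roles permuted. In particular $\gamma(\mu)\ge1/q_0$.

\paragraph{Entropy.} By the duality theorem of Carlen and Cordero-Erausquin \cite{CC09}, $s\in\BL(\mu)$ if and only if every distribution $\nu$ on $\supp(\mu)$ satisfies
\begin{equation}\label{eq:ent}
\sum_{i=1}^3s_i\,\KL(\nu_i\|\mu_i)\le\KL(\nu\|\mu).
\end{equation}

\section{Proof Overview}

\subsection{Where the Exponent Comes From}

Suppose we could write $\Lambda(f,g,h)\approx\sum_j\Lambda(f_j,g_j,h_j)$, where the pieces are $1$-bounded and $f_j$ is the part of $f$ near one character. Suppose also that their squared norms $a_j,b_j,c_j$ each sum to at most $1$. For an optimal $s$ in Definition~\ref{def:kappa}, boundedness and $s_1\le\frac12$ give $|f_j|\le(|f_j|^2)^{s_1}$, and similarly for $g_j$ and $h_j$. Then \eqref{eq:BL} and H\"older's inequality give
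\[ \eps\lesssim\sum_ja_j^{s_1}b_j^{s_2}c_j^{s_3}\le(\max_ja_j)^\gamma. \]
So some piece of $f$ has norm at least about $\eps^\kappa$. We carry out this argument with a loss of $\eps^{O(\eta)}$.

\subsection{Reducing to Polynomially Many Characters}

Sections~\ref{sec:swap} and~\ref{sec:poly} show that only $\eps^{-O(1)}$ characters matter, each multiplied by a function of degree $O(\log(2/\eps))$. The value of the exponent is irrelevant at this stage. The main step is Theorem~\ref{thm:swap}, which we prove variationally. We choose $u$ so that $f\otimes u\otimes u$ is as symmetric as possible in every coordinate. The second-order optimality conditions force the one-coordinate marginals of $u$ to be nearly of rank one, and this identifies $P$.

\subsection{Getting Bounded Pieces}

We group the characters into clusters and cut $f,g,h$ accordingly. Orthogonal projections destroy boundedness, so we let the cutoffs act only on a sparse random set $S$ of coordinates, and then average over $S$. For each $S$, the resulting function has $2$-norm at most $1$ on \emph{every} subcube with live set $S$. Section~\ref{sec:BL} shows that this weaker property can replace boundedness in the computation above. Section~\ref{sec:main} constructs the pieces.

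\section{Product Vectors and Their Properties}\label{sec:product}

For a product vector $P$ and $S\subseteq[n]$, let $N_P^S=\sum_{i\in S}Q_{P_i}$. Let $\Pi^S_{P,d}$ project onto the eigenspaces of $N_P^S$ with eigenvalue at most $d$. Define
\[ D_S(P,P')=\sum_{i\in S}\big(1-|\ip{P_i}{P_i'}|^2\big)=\frac12\sum_{i\in S}\|P_iP_i^*-P_i'P_i'^*\|_{\rm HS}^2, \]
so that $\sqrt{D_S}$ satisfies the triangle inequality. We omit $S$ when $S=[n]$.

A \emph{restriction} is a string $W\in(\Sigma\cup\{*\})^n$. Its live set is $S(W)=\{i:W_i=*\}$, and $f_W$ is the induced function on $\Sigma^{S(W)}$. Under the distribution $\cR_t$, each coordinate independently is $*$ with probability $t$ and is otherwise drawn from $\mu_1$. The $Q_{P_i}$ are commuting projections, so for $\theta\ge0$,
\begin{equation}\label{eq:restr}
\E_{S\sim_t[n]}\theta^{N_P^S}=(1-t+t\theta)^{N_P},\qquad
\E_{W\sim\cR_t}\ip{\theta^{N_P^{S(W)}}f_W}{f_W}=\ip{(1-t+t\theta)^{N_P}f}{f}.
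\end{equation}
For $\theta=0$, the second expectation is $\E_W|\ip{f_W}{P|_{S(W)}}|^2$.

\begin{lemma}\label{lem:geom}
For product vectors $P,P'$ with $D=D(P,P')$, we have $\|2^{-N_P}2^{-N_{P'}}\|\le e^{-D/9}$ and $\|2^{N_{P'}}4^{-N_P}\|\le e^{3D}$. Consequently,
\[ \|\Pi_{P,d}\Pi_{P',d'}\|\le2^{d+d'}e^{-D/9},\qquad\|(I-\Pi_{P',d'})\Pi_{P,d}\|\le2^{2d-d'}e^{3D}. \]
\end{lemma}
\begin{proof}
The first two operators are tensor products, so take $n=1$ and write $Q,Q'$ for the two projections. For a unit vector $v$, let $w=2^{-Q'}v$. Then $\|2^{-Q}w\|^2=1-\frac34(\|Q'v\|^2+\|Qw\|^2)$, while
\[ \sqrt D\le\|Qv\|+\|Q'v\|\le\|Qw\|+\tfrac32\|Q'v\|. \]
Hence $\|2^{-Q}w\|^2\le1-3D/13$. For the second bound, $\|Q-Q'\|=\sqrt D$ gives, for every $w$,
\[ \|2^{Q'}w\|^2=\|w\|^2+3\|Q'w\|^2\le(1+6D)\|w\|^2+6\|Qw\|^2\le(1+6D)\|4^Qw\|^2.\qedhere \]
\end{proof}

For $\chi\in\cG^n$, the symbols $N_\chi$ and $\Pi_{\chi,d}$ refer to the component of $\chi$ on the alphabet at hand. We let $D_S(\chi,\psi)=D_S(\chi_\Sigma,\psi_\Sigma)$. \emph{The distances between the other components agree with this one up to constant factors.} Indeed, in one coordinate the three distances are the variances of the components of the character $\chi\bar\psi$. If one component varies by at most $\delta$, then so does the product of the other two. Following paths in the connected graph of those two, each of them varies by $O(\delta)$.

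The next lemma says that the part of $f$ near $\chi$ only interacts with the parts of $g$ and $h$ near $\chi$.

\begin{lemma}[Locality]\label{lem:local}
There is a constant $c_0\in(0,1]$ such that for all $\chi\in\cG^n$ and $\tau\in[0,1]$,
\[ |\Lambda(f,g,h)|\le\|e^{\tau N_\chi}f\|_2\,\|e^{-c_0\tau N_\chi}g\|_2\,\|h\|_{q_0}. \]
The same holds with the roles of the three functions permuted.
\end{lemma}
\begin{proof}
Dividing $f,g,h$ by the components of $\chi$, we may assume $\chi=1$. Write $N=N_\chi$. Let $\rho\in(\frac12,1)$ be a constant such that $\rho^2$ bounds the maximal correlation of $y$ and $z$. We first show that for a large constant $K\ge e$,
\begin{equation}\label{eq:endpoint}
|\Lambda(f,g,h)|\le\|K^Nf\|\,\|\rho^Ng\|\,\|h\|.
\end{equation}
The term $\Lambda(f^{=A},g^{=B},h^{=B'})$ vanishes if some coordinate lies in exactly one of $A,B,B'$. Otherwise $B\setminus A=B'\setminus A$. Condition on the coordinates in $A$, and use $\|f^{=A}\|_\infty\le\alpha^{-|A|/2}\|f^{=A}\|$. This bounds the term by
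\[ \alpha^{-|A|/2}\rho^{2|B\setminus A|}\|f^{=A}\|\,\|g^{=B}\|\,\|h^{=B'}\|. \]
So $|\Lambda(f,g,h)|$ is at most the $n$th tensor power of the form
\[ u_0(v_0w_0+\rho v_1w_1)+\sigma u_1(v_1w_0+v_0w_1+v_1w_1),\qquad\sigma=1/(K\rho\sqrt\alpha), \]
evaluated at the vectors $(K^{|A|}\|f^{=A}\|)_A$, $(\rho^{|B|}\|g^{=B}\|)_B$ and $(\|h^{=B'}\|)_{B'}$. For non-negative unit vectors $v,w$, put $\xi=v_1^2+w_1^2$. The squares of the two brackets are at most $1-\frac{1-\rho}2\xi$ and $5\xi$. Hence this non-negative form has $\ell_2$ norm at most $1$ for large $K$, and so do its tensor powers. This proves \eqref{eq:endpoint}.

By \eqref{eq:22q} and \eqref{eq:endpoint}, the function $\zeta\mapsto\Lambda(K^{-\zeta N}f,\rho^{-\zeta N}g,h)$ is bounded by $\|f\|\|g\|\|h\|_{q_0}$ on the lines $\mathrm{Re}\,\zeta\in\{0,1\}$. Apply the three lines theorem at $\zeta=\tau/\log K$.
\end{proof}

\section{Proof of Theorem~\ref{thm:swap}: the Inverse Theorem for the Swap Norm}\label{sec:swap}

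Let $\eps=\swap(f)>0$. In this section constants depend only on $m$. We work with three copies of $L^2(\Sigma^n)$, and superscripts indicate the copies on which an operator acts. Let $I-R_i$ be the projection that symmetrizes the three copies of coordinate $i$. Set
\[ H=\sum_iR_i,\qquad\theta=\sqrt{1-\tfrac1{6m}},\qquad\Psi(u)=\theta^H(f\otimes u\otimes u). \]
Let $u$ maximize $\|\Psi(u)\|$ over unit vectors. Put $\psi=\Psi(u)/\|\Psi(u)\|$ and $\Delta_i=\|R_i\psi\|^2$.

\begin{lemma}\label{lem:three}
We have $\|\Psi(u)\|\ge\eps^2$ and $\sum_i\Delta_i\le O(\log(1/\eps))$.
\end{lemma}
\begin{proof}
In one coordinate, consider $X=\mathsf S^{(12)}\mathsf S^{(23)}$. It acts as $1$ on the trivial representation of $S_3$, as $0$ on the sign representation, and with norm $\frac12$ on the two-dimensional one. Thus $X^*X\le\theta^{2R_i}$, and $\|\Psi(f)\|\ge|\ip{X^{\otimes n}f^{\otimes3}}{f^{\otimes3}}|$. Write $\mathsf S^{\otimes n}(f\otimes f)$ as a symmetric matrix $(V_{ab})$ in an orthonormal basis of $L^2(\Sigma^n)$. The last inner product equals
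\[ \sum_b\Big|\sum_aV_{ab}\overline{f_a}\Big|^2\ge\Big|\sum_{a,b}V_{ab}\overline{f_af_b}\Big|^2=\eps^2. \]
This proves the first claim. It implies $\ip{\theta^{-2H}\psi}\psi\le\eps^{-4}$, and the second claim follows by Jensen's inequality.
\end{proof}

Let $P_i$ be a top unit eigenvector of the reduced density matrix of $u$ on coordinate $i$, that is, of the partial trace of $uu^*$ over the other coordinates.

\begin{lemma}\label{lem:hessian}
For every $i$, $\|Q_{P_i}^{(1)}\psi\|^2\le O(\Delta_i)$.
\end{lemma}
\begin{proof}
Fix $i$ and drop it from the notation. Let $e_1=P_i,e_2,\dots,e_m$ be an orthonormal eigenbasis of the reduced density matrix. Let $Q=I-e_1e_1^*$ and $\beta=\|Qu\|^2$, so that $1-\beta\ge1/m$. Consider the following operators on coordinate $i$:
\[ A_1=\beta I-Q,\qquad A_a=e_1e_a^*\quad(2\le a\le m). \]
They satisfy $\ip{A_au}u=0$ and $\sum_a\|A_au\|^2=\beta(1-\beta)+\beta=\beta(2-\beta)$.

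Put $B_a=A_a^{(2)}+A_a^{(3)}$ and $\tilde B_a=\theta^RB_a\theta^{-R}$. Then $\Psi(e^{\zeta A_a}u)=e^{\zeta\tilde B_a}\Psi(u)$ for $\zeta\in\bbC$. By maximality,
\[ \|e^{\zeta\tilde B_a}\psi\|^2\le\|e^{\zeta A_a}u\|^4, \]
with equality at $\zeta=0$. Compare the first-order terms. Then average over the argument of $\zeta$ and compare the terms in $|\zeta|^2$. This gives
\begin{equation}\label{eq:opt}
\ip{\tilde B_a\psi}\psi=0,\qquad\|\tilde B_a\psi\|^2\le2\|A_au\|^2.
\end{equation}

Write $\psi_1=R\psi$ and $\psi_0=\psi-\psi_1$. Let $Y=Q^{(2)}+Q^{(3)}$ and $\nu=\ip{Y\psi_0}{\psi_0}$. Since $B_1=2\beta-Y$, the first identity in \eqref{eq:opt} gives
\[ 2\beta=\ip{Y(\psi_0+\theta^{-1}\psi_1)}{\psi_0+\theta\psi_1}=\nu+O(\sqrt{\nu\Delta}+\Delta). \]
Hence $\nu=O(\beta+\Delta)$, and then $\nu=2\beta+O(\xi)$, where $\xi=\sqrt{\beta\Delta}+\Delta$.

Consider vectors that are symmetric in the second and third copies of coordinate $i$. On them, the cross terms of $\sum_{a\ge2}B_a^*B_a$ act as the projection onto $\{Y=1\}$, and the other terms sum to $Y$. So this operator acts as $Y(3-Y)$. Adding $B_1^2=(2\beta-Y)^2$ gives
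\[ \sum_a\|B_a\psi_0\|^2=(3-4\beta)\nu+4\beta^2\|\psi_0\|^2=2\beta(3-2\beta)+O(\xi). \]
Also $\|\tilde B_a\psi\|\ge\theta\|B_a\psi_0\|-2\sqrt\Delta$. Summing the inequality in \eqref{eq:opt} over $a$, we get
\[ \theta^2\cdot2\beta(3-2\beta)\le2\beta(2-\beta)+O(\xi). \]
Now $\theta^2(3-2\beta)-(2-\beta)\ge1-\beta-\frac1{2m}\ge\frac1{2m}$. Therefore $\beta=O(\xi)$, which means $\beta=O(\Delta)$ and $\nu=O(\Delta)$. Finally, $\psi_0$ is symmetric in all three copies of coordinate $i$, so $\|Q^{(1)}\psi_0\|^2=\nu/2$. Thus $\|Q^{(1)}\psi\|^2\le\nu+2\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:swap}]
Let $P=\prod_iP_i$. The two lemmas give $\ip{N_P^{(1)}\psi}\psi\le O(\log(1/\eps))$. By Jensen's inequality and Lemma~\ref{lem:three},
\[ \|\theta^{N_P^{(1)}}\theta^H(f\otimes u\otimes u)\|^2\ge\eps^{O(1)}. \]
In one coordinate, with $Q=Q_{P_i}^{(1)}$, every $w$ satisfies $\|Qw\|\le\|Rw\|+\|Q\theta^Rw\|$. Hence
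\[ \|\theta^Q\theta^Rw\|^2=\|w\|^2-(1-\theta^2)\big(\|Rw\|^2+\|Q\theta^Rw\|^2\big)\le\|w\|^2-\tfrac1{12m}\|Qw\|^2. \]
That is, $\theta^R\theta^{2Q}\theta^R\le(1-\frac1{12m})^Q$. Take the tensor product of these inequalities and evaluate it on $f\otimes u\otimes u$.
\end{proof}

\section{A Decomposition with Polynomially Many Characters}\label{sec:poly}

In this section $\ell\ge1$, and a quantity is \emph{noticeable} if it is at least $e^{-O(\ell)}$. We prove an inverse theorem with an unspecified exponent. For the decomposition that follows from it, we need to allow $f$ to be unbounded.

\begin{proposition}\label{prop:poly}
There is a constant $\tau_0>0$ with the following property. If $\|f\|_2\le1$, the functions $g,h$ are $1$-bounded, and $|\Lambda(f,g,h)|\ge e^{-\ell}$, then $\|e^{-\tau_0N_\chi}f\|$ is noticeable for some $\chi\in\cG^n$.
\end{proposition}

For a $1$-bounded $g$, let $Gf(z)=\E[f(x)g(y)\mid z]$. By Lemma~\ref{lem:pair}, both $G$ and $G^*$ are contractions from $L^r$ to $L^{(1+c)r}$ for $r\ge2$. If $\|f\|\le1$, then Jensen's inequality for the spectral measure of $G^*G$ gives
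\begin{equation}\label{eq:power}
\|G(G^*G)^mf\|\ge\|Gf\|^{2m+1}.
\end{equation}

\subsection{From 3-Wise Correlation to the Swap Norm}

The following is an $L^2$ variant of the reduction in \cite{BKLM}. It uses the path trick of \cite{BKM1}.

\begin{lemma}\label{lem:toswap}
There is a constant $t_0>0$ such that if $\|f\|\le1$ and $\|Gf\|\ge e^{-\ell}$, then $\E_{W\sim\cR_{t_0}}\swap(f_W)^{1/4}$ is noticeable.
\end{lemma}
\begin{proof}
Let $m=|\Sigma|$ and $\phi=G(G^*G)^mf$. Then $\|\phi\|_2$ is noticeable and $\|\phi\|_{2+c}\le1$, so $\|\phi\|_1$ is noticeable by H\"older's inequality. Write $\|\phi\|_1=\E[\phi h']$ with $h'$ unimodular, and expand $\phi$. The result has the form $\E[f(x)g'(y')h'(z)]$, taken over a power of the following distribution $\mu'$.

Start at $x\sim\mu_1$ and take $2m+1$ steps of the random walk defined by $\mu_{xz}$. Label each edge traversed by a symbol of $\Gamma$ drawn from the conditional law. Output $x$, the list $y'$ of labels, and the endpoint $z$. The function $g'$ is a product of copies of $g$ and $\bar g$, so it is $1$-bounded.

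Every pair $(x,z)$ occurs under $\mu'$. Walks that stay on one edge, with one label, give a copy of $\supp(\mu)$ inside $\supp(\mu')$. So $\mu'_{xy'}$ is connected, where the second alphabet consists of the lists that occur. We may therefore repeat the argument on $\mu'$ with the last two variables exchanged.

We obtain a distribution $\mu''$ with first marginal $\mu_1$ and atoms of probability $\Omega(1)$, under which $f$ has noticeable correlation with two $1$-bounded functions. Its first two variables have full support, and its support contains a copy of $\supp(\mu')$. Hence there are values $y^*$ and $z^*$ of its last two variables, each of which is compatible with every $x$.

For a small constant $t_0$, we can thus write $\mu''=(1-t_0)\nu+\frac{t_0}2\nu_A+\frac{t_0}2\nu_B$. Here all three distributions have first marginal $\mu_1$, the third variable equals $z^*$ under $\nu_A$, and the second equals $y^*$ under $\nu_B$. Condition on the sets $A,B$ of coordinates drawn from $\nu_A,\nu_B$, and on the values of all other coordinates. This defines $W\sim\cR_{t_0}$ with $S(W)=A\cup B$. Given $W$, the set $A$ is a uniform subset of $S(W)$.

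The conditional correlation has the form $\E[f_W(x_A,x_B)g''(x_A)h''(x_B)]$ with $1$-bounded $g'',h''$. It is at most the top singular value of $f_W$ across the cut $(A,B)$. The sum of the fourth powers of these singular values is $\ip{\mathsf F_A(f_W\otimes f_W)}{f_W\otimes f_W}$, where $\mathsf F_A$ swaps the two copies of the coordinates in $A$. Its average over $A$ is $\swap(f_W)$. Jensen's inequality finishes the proof.
\end{proof}

\subsection{From Product Vectors to Characters}

For $v\in L^2(\Sigma^n)$, let $\|v\|_\Lambda=\sup\{|\Lambda(v,g,h)|:\|g\|=\|h\|=1\}$. This is an operator norm, so it is multiplicative under tensor products.

\begin{lemma}\label{lem:char}
Every product vector $P$ satisfies $\|P\|_{4/3}^C\,\|P\|_\Lambda\le\exp\big(-c\min_{\chi\in\cG^n}D(P,\chi_\Sigma)\big)$.
\end{lemma}
\begin{proof}
It suffices to take $n=1$. Choose unit vectors $g,h$ with $\|P\|_\Lambda=\E[Pgh]$. Let $w=|Pgh|$, and let $\zeta$ be the product of the three phases, choosing a phase arbitrarily where a function vanishes. Put
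\[ \beta=\||P|-1\|^2,\qquad\beta'=\||g|-1\|^2+\||h|-1\|^2. \]
By connectivity, $\E|gh|\le1-c\beta'$. Since $\E|P|\le1$,
\[ \E w\le\E|gh|+\E(|P|-1)(|gh|-1)\le1+C\beta-c\beta'. \]
Moreover, $\E w-\|P\|_\Lambda=\frac12\E w|\zeta-1|^2\ge0$. Pointwise we have $|\zeta-1|^2\le2w|\zeta-1|^2+16(w-1)^2$, and $\E(w-1)^2=O(\beta+\beta')$. Together these give
\[ \|P\|_\Lambda\le1+C\beta-c\,\E|\zeta-1|^2. \]
The map from the three phases to $\zeta$ is a homomorphism between tori with kernel $\cG$. Given $\alpha$, there are finitely many such homomorphisms. So the phases are within $O(\|\zeta-1\|)$ of some $\chi\in\cG$, and
\[ D(P,\chi_\Sigma)\le\|P-\chi_\Sigma\|^2\le O(\beta+\E|\zeta-1|^2). \]
The lemma follows because $\|P\|_{4/3}^2\le\|P\|_1=1-\beta/2$.
\end{proof}

\subsection{Analysis of a Direct Product Test}

Let $\Omega=\Sigma\cup\{*\}$, and let $\omega$ be a symmetric distribution on $\Omega^2$ that gives every pair probability at least a positive constant. Let $\mathbb B$ be the unit ball of a Euclidean space. Suppose that each $W$ in a set $\cD\subseteq\Omega^n$ is assigned a string $F(W)\in\mathbb B^{S(W)}$, and define
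\[ d(W,W')=\sum_{i\in S(W)\cap S(W')}|F(W)_i-F(W')_i|^2. \]

\begin{lemma}\label{lem:dp}
Suppose that $\Pr_{\omega^{\otimes n}}[W,W'\in\cD,\ d(W,W')\le\ell]\ge e^{-\ell}$. Then there is $\Theta\in\mathbb B^n$ such that, with noticeable probability, $W\in\cD$ and $\sum_{i\in S(W)}|F(W)_i-\Theta_i|^2\le O(\ell)$.
\end{lemma}
\begin{proof}
Extend $F$ by zero outside $\cD$. Let $\bbP$ be the law of the stationary Markov chain $W_0,\dots,W_3$ whose consecutive pairs have law $\omega^{\otimes n}$. Define $\bbQ$ in the same way from $\omega^{\otimes n}$ conditioned on the event in the hypothesis. Both chains are reversible, and the chain rule gives $\KL(\bbQ\|\bbP)\le3\ell$. Write $S_j=S(W_j)$.

\emph{Agreement at distance three.} Let $d'$ be the part of the sum $d(W_0,W_3)$ coming from $i\in S_1\cap S_2$. Under $\bbQ$, the triangle inequality gives $d'\le9\ell$. Under $\bbP$, given $W_0$ and $W_3$, each $i\in S_0\cap S_3$ lies in $S_1\cap S_2$ independently with constant probability. The summands lie in $[0,4]$, so $\E_\bbP\exp(c\,d(W_0,W_3)-d')\le1$. The inequality $\E_\bbQ Z\le\KL(\bbQ\|\bbP)+\log\E_\bbP e^Z$ now gives $\E_\bbQ\,d(W_0,W_3)=O(\ell)$.

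\emph{Voting.} For $W$ in the support of $W_0$ under $\bbQ$, define
\[ p_i(W)=\bbQ[i\in S_1\mid W_0=W],\qquad\Theta(W)_i=\E_\bbQ[F(W_1)_i\mid W_0=W,\ i\in S_1], \]
with $\Theta(W)_i=0$ if $p_i(W)=0$. By Jensen's inequality and the Markov property,
\begin{align*}
\E_\bbQ\sum_{i\in S_0}p_i(W_0)|F(W_0)_i-\Theta(W_0)_i|^2&\le\E_\bbQ\,d(W_0,W_1)\le\ell,\\
\E_\bbQ\sum_ip_i(W_1)p_i(W_2)|\Theta(W_1)_i-\Theta(W_2)_i|^2&\le\E_\bbQ\,d(W_0,W_3)=O(\ell).
\end{align*}
Under $\bbP$, given $W_0$, the events $i\in S_1$ are independent and have probability at least a constant $c$. By superadditivity of relative entropy and Pinsker's inequality, the expected number of $i$ with $p_i(W_0)<c/2$ is $O(\ell)$. So both sums still have expectation $O(\ell)$ when the weights $p_i$ are removed.

Let $\cD'$ be the set of $W$ in the support with $\sum_{i\in S(W)}|F(W)_i-\Theta(W)_i|^2\le C\ell$. By Markov's inequality, with $\bbQ$-probability at least $\frac12$ we have $W_1,W_2\in\cD'$ and $|\Theta(W_1)-\Theta(W_2)|^2\le C\ell$. Hence
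\[ \mathcal K(W,W')=1_{\cD'}(W)1_{\cD'}(W')e^{-|\Theta(W)-\Theta(W')|^2} \]
has noticeable expectation under $\omega^{\otimes n}$.

\emph{Small-set expansion.} Put $\phi_v(W)=1_{\cD'}(W)e^{-2|\Theta(W)-v|^2}$. With Lebesgue measure suitably normalized, $\mathcal K(W,W')=\int\phi_v(W)\phi_v(W')\,dv$. By Lemma~\ref{lem:pair} for $\omega$ and H\"older's inequality,
\[ \E_{\omega^{\otimes n}}\mathcal K\le\int\|\phi_v\|_p^2\,dv\le\Big(\int\|\phi_v\|_1^2\,dv\Big)^{2/p-1}\Big(\int\|\phi_v\|_2^2\,dv\Big)^{2-2/p}. \]
The last integral is at most $1$. The one before it is the expectation of $\mathcal K$ on \emph{independent} $W,W'$, which is therefore noticeable. Fix the best $W'$ and take $\Theta=\Theta(W')$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:poly}}

Take a constant $m\ge1$ so large that $f'=(G^*G)^mf$ has $\|f'\|_4\le1$. Write $f'=G^*v$ with $\|v\|\le1$. Since $\|Gf\|\ge e^{-\ell}$, \eqref{eq:power} shows that $\|Gf'\|$ is noticeable.

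\emph{Local structure.} Apply Lemma~\ref{lem:toswap} to $f'$. We have $\swap(f'_W)\le\|f'_W\|_2^4$ and $\E\|f'_W\|_4^4\le1$. So with noticeable probability over $W_0\sim\cR_{t_0}$, the value $\swap(f'_{W_0})$ is noticeable and $\|f'_{W_0}\|_4\le e^{O(\ell)}$.

Let $W,W'$ be independent further restrictions of $W_0$, each keeping a live coordinate alive with probability $t_1=1/(12|\Sigma|)$. For $W_0$ as above, Theorem~\ref{thm:swap} and \eqref{eq:restr} give a product vector $P$ on $S(W_0)$ for which $|\ip{f'_W}{P|_{S(W)}}|$ has a noticeable second moment. Its fourth moment is at most $\|f'_{W_0}\|_4^4$. By the Paley--Zygmund inequality, for some constant $C_1$, with noticeable probability both $f'_W$ and $f'_{W'}$ have correlation at least $e^{-C_1\ell}$ with restrictions of the same product vector.

Call $W$ \emph{regular} if $\|f'_W\|_4$ and $\E[\,|v(z)|^2\mid x\text{ agrees with }W]$ are both at most $e^{C_2\ell}$. For large $C_2$, Markov's inequality lets us also require that $W$ and $W'$ are regular.

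\emph{Short lists.} Let $\cD$ be the set of regular $W$ such that $|\ip{f'_W}P|\ge e^{-C_1\ell}$ for some product vector $P$. For any such $P$, H\"older's inequality shows that $\|P\|_{4/3}$ is noticeable. Expanding $f'=G^*v$ and conditioning on $y,z$ outside $S(W)$ shows that $\|P\|_\Lambda$ is noticeable too. By Lemma~\ref{lem:char},
\begin{equation}\label{eq:nearchar}
D(P,\psi_\Sigma)=O(\ell)\quad\text{for some }\psi\in\cG^{S(W)}.
\end{equation}
Let $\delta=e^{-(C_1+C_2)\ell}$. Among these $P$, take a maximal family whose pairwise inner products have absolute value at most $\delta^2/2$. It has at most $2/\delta^2$ members, as one sees by pairing $f'_W$ with their sum after aligning phases. Since $|\ip P{P'}|\le e^{-D(P,P')/2}$, every such $P$ has $D(P,P')=O(\ell)$ for some member $P'$.

Choose a member $P_W$ at random for each $W\in\cD$. For some outcome of these choices, with noticeable probability $W,W'\in\cD$ and $D_{S(W)\cap S(W')}(P_W,P_{W'})=O(\ell)$.

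\emph{Global structure.} The law of $(W,W')$ has the form required by Lemma~\ref{lem:dp}, with marginals $\cR_{t_0t_1}$. Apply that lemma, with $O(\ell)$ in place of $\ell$, to the Hermitian matrices $F(W)_i=P_{W,i}P_{W,i}^*$. Choose $\chi_i\in\cG$ so that $\chi_{i,\Sigma}\chi_{i,\Sigma}^*$ is nearest to $\Theta_i$. By \eqref{eq:nearchar} and the triangle inequality, $D_{S(W)}(P_W,\chi_\Sigma)=O(\ell)$ with noticeable probability. In that event, Lemma~\ref{lem:geom} gives
\[ e^{-C_1\ell}\le|\ip{f'_W}{P_W}|\le e^{O(\ell)}\|2^{-N_\chi^{S(W)}}f'_W\|. \]
By \eqref{eq:restr}, $\|e^{-\tau N_\chi}f'\|$ is noticeable for a constant $\tau\in(0,1)$.

Finally, Lemma~\ref{lem:local} and duality give
\[ \|e^{-\tau N_\chi}G^*w\|\le\|e^{-c_0\tau N_{\bar\chi}}w\|,\qquad\|e^{-\tau N_{\bar\chi}}Gw'\|\le\|e^{-c_0\tau N_\chi}w'\| \]
for all $w,w'$ and $\tau\in[0,1]$. Iterating, $\|e^{-\tau N_\chi}f'\|\le\|e^{-c_0^{2m}\tau N_\chi}f\|$. \qed

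\medskip
We turn this into a decomposition by a Hahn--Banach argument (see \cite{Gow10}) and Maurey's sampling argument \cite{Pis81}.

\begin{corollary}\label{cor:decomp}
Let $g,h$ be $1$-bounded, and let $F(x)=\E[\overline{g(y)h(z)}\mid x]$, so that $\Lambda(f,g,h)=\ip fF$. For every $\ell\ge1$ there are $k$ with $\ell\le k\le O(\ell)$, a set $\Xi\subseteq\cG^n$ of size at most $e^k$, and functions $F_\chi=\Pi_{\chi,k}F_\chi$, such that
\[ \Big\|F-\sum_{\chi\in\Xi}F_\chi\Big\|\le e^{-3\ell},\qquad\sum_{\chi\in\Xi}\|F_\chi\|\le e^k. \]
\end{corollary}
\begin{proof}
Let $\xi=e^{-3\ell}/3$ and $B=e^{C\ell}$. Let $\mathcal C$ be the convex hull of $\{e^{-\tau_0N_\chi}v:\chi\in\cG^n,\ \|v\|\le B\}$. If $F$ is at distance more than $\xi$ from $\mathcal C$, then some unit vector $f$ satisfies
\[ 1\ge|\ip fF|>\xi+B\max_\chi\|e^{-\tau_0N_\chi}f\|. \]
For large $C$ this contradicts Proposition~\ref{prop:poly}. So $F$ is within $\xi$ of a convex combination of the generators. By independent sampling, this combination is within $\xi$ of an average of $\lceil B^2/\xi^2\rceil$ generators. Applying $\Pi_{\chi,k}$ to each of them changes the average by at most $Be^{-\tau_0k}$, which is at most $\xi$ for a suitable $k=O(\ell)$.
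\end{proof}

\section{A Brascamp--Lieb Inequality for Locally Bounded Functions}\label{sec:BL}

Fix $s$ attaining the maximum $\gamma=\gamma(\mu)$ in Definition~\ref{def:kappa}. Each $s_i$ lies in $[\gamma,\frac12]$. For $\eta\in(0,\frac14]$, set
\[ \bar s_i=\frac{s_i}{1+\eta},\qquad r_i=\frac1{2\bar s_i}\in[1+\eta,\,O(1)]. \]

\begin{definition}
Let $B\ge1$. A function $f$ is \emph{$(t,B)$-locally bounded with mass $a$} if $f=\E_{S\sim_t[n]}f_S$, where $\E_S\|f_S\|_2^2=a$, and every restriction of $f_S$ with live set $S$ has $2$-norm at most $1$ and $4$-norm at most $B$.
\end{definition}

\begin{proposition}\label{prop:BL}
There is $t\in(0,\frac12]$ with $t=\Omega(\eta^3)$ such that the following holds. If $f_1,f_2,f_3$ are $(t,B)$-locally bounded with masses $a_1,a_2,a_3$, then
\[ |\Lambda(f_1,f_2,f_3)|\le B^{O(\eta)}a_1^{\bar s_1}a_2^{\bar s_2}a_3^{\bar s_3}. \]
\end{proposition}

The proof has two steps. Pairwise connectivity lets us add a little noise on the right side of \eqref{eq:BL}. That noise then absorbs the random set $S$.

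\subsection{Adding Noise to the Right Side}

\begin{lemma}\label{lem:smooth}
There is $u\in(0,1)$ with $u=\Omega(\eta^2)$ such that for all $n$ and all $f_1,f_2,f_3$,
\[ |\Lambda(f_1,f_2,f_3)|\le\prod_{i=1}^3\big\|T_{1-u}|f_i|^2\big\|_{r_i}^{1/2}. \]
\end{lemma}
\begin{proof}
Let $\lambda$ be a small constant times $\eta$. Given $(x,y,z)\sim\mu$, define an observation $o$ as follows. With probability $1-\lambda$ it reveals the whole triple. Otherwise it is \emph{partial}, and reveals only $y$ or only $z$, with equal probability. The observation records which case occurred. Let $K_i$ map a function on the $i$th alphabet to its conditional expectation given $o$. Let $\E'$ denote expectation conditioned on $o$ being partial.

Given independent observations of all $n$ coordinates, the strings $y$ and $z$ are independent, because in each coordinate one of them is known. By Cauchy--Schwarz,
\[ |\Lambda(f_1,f_2,f_3)|\le\E\prod_i\big(K_i^{\otimes n}|f_i|^2\big)^{1/2}. \]
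So it is enough to prove, for all real and possibly signed $\phi_i$, that
\begin{equation}\label{eq:signed}
\E\prod_i|K_i^{\otimes n}\phi_i|^{1/2}\le\prod_i\|T_{1-u}\phi_i\|_{r_i}^{1/2}.
\end{equation}
We will prove the case $n=1$ for functions $\phi_i$ with values in an arbitrary real $L^{r_i}$ space, with $|\cdot|$ denoting the norm of that space. This implies \eqref{eq:signed} by induction. Indeed, fix the first observation and apply the induction hypothesis to the other coordinates. Then apply the vector-valued inequality to the first coordinate.

\emph{A scalar estimate.} We claim that for a real function $\phi$ on the $i$th alphabet and $r=r_i$,
\begin{equation}\label{eq:scalar}
\|\phi\|_r^r-\|T_{1-u}\phi\|_r^r\le\frac{Cu}\eta\big(\|\phi\|_r^r-\E'|K_i\phi|^r\big).
\end{equation}
Normalize so that $\max|\phi|=1$, and let $\delta=\max\phi-\min\phi$. By convexity, the left side is at most $ru\,\mathrm{Cov}(\mathrm{sgn}(\phi)|\phi|^{r-1},\phi)$. This is $O(u\delta^2)$. The bound is trivial for $\delta\ge\frac12$, and otherwise $\phi$ has constant sign and $|\phi|\ge\frac12$.

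For the right side, walk from a maximizer of $|\phi|$ in the connected graph between the $i$th variable and another variable among $y,z$. Stop when $\phi$ has changed by at least $\delta/4$. Along the way we meet two symbols with a common neighbor, whose values $v,v'$ satisfy $|v|\ge\frac12$ and $|v-v'|\ge c\delta$. The gap in Jensen's inequality at the observation of this neighbor gives
\[ \|\phi\|_r^r-\E'|K_i\phi|^r\ge c\Big(|v|^r+|v'|^r-2\Big|\frac{v+v'}2\Big|^r\Big)\ge c'\eta\delta^2. \]
Here we used that $|\cdot|^r$ is convex, with second derivative $\Omega(\eta)$ on $\pm[\frac14,1]$. This proves \eqref{eq:scalar}. By Fubini's theorem, it also holds for $L^r$-valued $\phi$.

\emph{The case $n=1$.} Normalize so that $w_i=|\phi_i|^{r_i}$ has mean $1$. Put
\[ v_i=|K_i\phi_i|^{r_i}\le K_iw_i,\qquad a=\sum_i\|w_i-1\|_\infty^2,\qquad b=\sum_i(1-\E'v_i). \]
The left side of \eqref{eq:signed} is $(1-\lambda)I_0+\lambda I_1$, where $I_0=\E_\mu\prod_iw_i^{\bar s_i}$ and $I_1=\E'\prod_iv_i^{\bar s_i}$. The function $w^{1/(1+\eta)}$ has second derivative at most $-c\eta$ on $(0,1/\alpha]$. So \eqref{eq:BL} gives
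\[ I_0\le\prod_i\big(\E w_i^{1/(1+\eta)}\big)^{s_i}\le1-c\eta a. \]
We claim that $I_1\le1+Ca-cb$. If $a\ge\frac14$ this is clear, since $I_1=O(1)$ and $b\le3$. Otherwise $K_iw_i\in[\frac12,\frac32]$, and then
\[ \prod_iv_i^{\bar s_i}\le\prod_i(K_iw_i)^{\bar s_i}-c\sum_i(K_iw_i-v_i). \]
Since $\E'K_iw_i=1$, Taylor's theorem bounds the $\E'$-expectation of the product on the right by $1+Ca$. The claim follows.

For $\lambda$ a small enough multiple of $\eta$, the left side of \eqref{eq:signed} is therefore at most $1-c\eta b$. By \eqref{eq:scalar}, the right side is at least $1-Cub/\eta$. Take $u$ to be a small multiple of $\eta^2$.
\end{proof}

\subsection{Absorbing the Random Set}

Let $T_\rho^S$ denote the noise operator acting only on the coordinates in $S$.

\begin{lemma}\label{lem:absorb}
Let $q\ge2$, $u,\rho\in(0,1]$ and $0<t\le\alpha u\rho^2/q$. For any real functions $(\phi_S)_{S\subseteq[n]}$, with $S\sim_t[n]$,
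\[ \|T_{1-u}\E_S\phi_S\|_q^q\le\E_S\|T_\rho^S\phi_S\|_q^q. \]
\end{lemma}
\begin{proof}
The claim is that the linear map $(T_\rho^S\phi_S)_S\mapsto T_{1-u}\E_S\phi_S$ is an $L^q$ contraction. This map is a tensor power, so by Fubini's theorem we may take $n=1$. Let $\psi_0=\phi_\emptyset$ have mean $m_0$. Let $\psi_1=T_\rho\phi_{\{1\}}=m_1+v$, where $\E v=0$. Put $\theta=t+(1-t)u$, $t'=t/\theta$ and $m=(1-t')m_0+t'm_1$. Then
\[ T_{1-u}\E_S\phi_S=(1-\theta)\psi_0+\theta\psi,\qquad\text{where }\psi=m+\frac{(1-u)t'}\rho v. \]
Since $\sqrt{t'}/\rho\le\sqrt{\alpha/q}$, \eqref{eq:hyp} gives
\[ \|\psi\|_q^2\le m^2+t'\|v\|_2^2\le(1-t')\|\psi_0\|_2^2+t'\|\psi_1\|_2^2. \]
By convexity, $\|\psi\|_q^q\le(1-t')\|\psi_0\|_q^q+t'\|\psi_1\|_q^q$. By convexity again, the left side in the lemma is at most $(1-t)\|\psi_0\|_q^q+t\|\psi_1\|_q^q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:BL}]
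Take $u$ from Lemma~\ref{lem:smooth}, and let
\[ q=\max\{2,r_1,r_2,r_3\},\qquad\rho=\sqrt{\alpha/q}\cdot\sqrt{\alpha\eta},\qquad t=\alpha u\rho^2/q. \]
Let $f=\E_Sf_S$ be locally bounded with mass $a$. Put $\phi_S=|f_S|^2$ and $\phi=T_{1-u}\E_S\phi_S$. Then $T_{1-u}|f|^2\le\phi$ and $\E\phi=a$.

A restriction $\psi$ of $\phi_S$ with live set $S$ has $\|\psi\|_1\le1$ and $\|\psi\|_2\le B^2$. By both parts of \eqref{eq:hyp} and H\"older's inequality,
\[ \|T_\rho\psi\|_q^q\le\|\psi\|_{1/(1-\eta)}^q\le\|\psi\|_1^{q(1-2\eta)}\|\psi\|_2^{2q\eta}\le B^{4q\eta}\|\psi\|_1. \]
Average over the restriction and over $S$. Lemma~\ref{lem:absorb} gives $\E\phi^q\le B^{4q\eta}a$. By log-convexity of moments, $\E\phi^r\le B^{4q\eta}a$ for every $r\in[1,q]$. Substitute this in Lemma~\ref{lem:smooth}.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:noise}: the Optimal Exponent}\label{sec:main}

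Let $f,g,h$ be $1$-bounded with $|\Lambda(f,g,h)|\ge e^{-\ell}$ and $\ell>0$. Let $\eta$ be smaller than a suitable constant. We will show that
\begin{equation}\label{eq:goal}
\max_{\chi\in\cG^n}\|e^{-c\eta^6N_\chi}f\|\ge e^{-(\kappa+O(\eta))\ell}.
\end{equation}
Replacing $f,g,h$ by their $m$th tensor powers, and $\ell$ by $m\ell$, raises both sides to the power $m$. \emph{We may therefore assume that $\ell$ is large in terms of $\alpha$ and $\eta$.}

Take $t$ from Proposition~\ref{prop:BL}. Throughout, $S\sim_t[n]$. Take $k,\Xi,F_\chi$ from Corollary~\ref{cor:decomp}. We use parameters $k<k_1<k_2<k_3<k_4$, each a sufficiently large constant times the one before. These constants do not depend on $\eta$, so all five parameters are $O(\ell)$. Put $R=k_4/t$.

\subsection{Clustering the Characters}

We use ball growing, as in \cite{AP90}.

\begin{lemma}\label{lem:cluster}
There are a partition of $\Xi$ into clusters $A_j$ with centers $\chi_j\in\Xi$, and a coloring of the clusters with at most $1+ke^{\eta k}$ colors, with the following properties for the distance $\sqrt D$. Each $A_j$ lies within $3\sqrt R/\eta$ of $\chi_j$, and distinct clusters of the same color are more than $3\sqrt R$ apart.
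\end{lemma}
\begin{proof}
We create one color at a time. Let $U$ be the set of points not yet in a cluster. Pick $\chi\in U$, and let $U_i$ be the set of points of $U$ within $3i\sqrt R$ of $\chi$. Since $|U|\le e^k$, some integer $0\le i\le1/\eta$ has $|U_{i+1}|\le e^{\eta k}|U_i|$. Make $U_i$ a cluster, remove $U_{i+1}$ from $U$, and repeat until $U$ is empty. Each color covers at least an $e^{-\eta k}$ fraction of the points that were not yet in a cluster, which gives the bound on the number of colors.
\end{proof}

Let $A_j^+$ be the set of $\chi\in\Xi$ such that $D(\chi,\psi)\le R$ for some $\psi\in A_j$. Then $D(\chi,\chi_j)\le16R/\eta^2$ on $A_j^+$. Points in distinct enlarged clusters of the same color have $D\ge R$.

Call $S$ \emph{good} if all $\chi,\psi\in\Xi$ satisfy
\[ D(\chi,\psi)\ge R\ \Rightarrow\ D_S(\chi,\psi)\ge\frac{k_4}2,\qquad D(\chi,\psi)\le\frac{16R}{\eta^2}\ \Rightarrow\ D_S(\chi,\psi)\le\frac{32k_4}{\eta^2}. \]
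By the Chernoff bound and a union bound, $S$ is good except with probability $e^{-k_4/10}$.

\subsection{Constructing the Pieces}

All operators in this subsection act only on the coordinates in $S$, and we mostly suppress their dependence on $S$. Let $q=\max\{q_0,8\}$ and $K=\sqrt{q/\alpha}\ge e$. Characters are unimodular, so \eqref{eq:hyp} gives $\|w\|_q\le\|K^{N_\chi^S}w\|_2$ for every function $w$ of these coordinates.

We first need a partition of unity. It comes from measuring a few random coordinates and decoding the outcome by maximum likelihood.

\begin{lemma}\label{lem:povm}
There are positive semidefinite operators $E_j$ on $L^2(\Sigma^S)$ with $\sum_jE_j=I$, such that for all $\chi\in\Xi$ and $d\ge0$:
\begin{enumerate}
\item $\|E_j\Pi^S_{\chi,d}\|^2\le\sum_{\psi\in A_j}e^{Cd-cD_S(\chi,\psi)}$;
\item $\|K^{N_\chi^S}E_j\Pi^S_{\chi,d}\|\le(2K)^d$.
\end{enumerate}
\end{lemma}
\begin{proof}
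Let $X_1,\dots,X_r$ be a Hilbert--Schmidt orthonormal basis of the Hermitian operators on $L^2(\Sigma)$, and let $\sigma=1/(2K^2)$. The operators
\[ M_\perp=(1-\sigma)I,\qquad M_{a,\pm}=\frac\sigma{2r}\Big(I\pm\frac{X_a}2\Big) \]
sum to $I$. For a unit vector $v$, the probabilities $p_v(o)=\ip{M_ov}v$ are all $\Omega(1)$. Moreover, $\sum_o(p_v(o)-p_{v'}(o))^2$ is a positive constant times $D(v,v')$.

For a string of outcomes $o=(o_i)_{i\in S}$, let $M_o=\bigotimes_iM_{o_i}$. Decode $o$ to a character $\psi\in\Xi$ that maximizes $\prod_ip_{\psi_i}(o_i)$. Let $E_j$ be the sum of $M_o$ over the strings decoded into $A_j$.

For item 1 we use the Bhattacharyya bound. A string decoded to $\psi$ is at least as likely under $\psi$ as under $\chi$. Hence
\[ E_j\le\sum_{\psi\in A_j}\bigotimes_{i\in S}B_{\psi,i},\qquad B_{\psi,i}=\sum_o\sqrt{p_{\psi_i}(o)/p_{\chi_i}(o)}\,M_o. \]
Write $B=B_{\psi,i}$ and $\delta=D(\chi_i,\psi_i)$. Then $\|B-I\|=O(\sqrt\delta)$ and $\ip{B\chi_i}{\chi_i}\le1-c\delta$. For $w=w_0\chi_i+w_1$ with $w_1\perp\chi_i$, it follows that
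\[ \ip{(B-I)w}w\le-c\delta|w_0|^2+C\sqrt\delta\,|w_0|\|w_1\|+C\|w_1\|^2\le-\tfrac c2\delta|w_0|^2+C'\|w_1\|^2. \]
So $B\le e^{-c\delta/2}e^{C''Q_{\chi_i}}$. Take tensor products and use $E_j^2\le E_j$.

For item 2, group the strings by the set $U=\{i:o_i\ne\perp\}$. This writes $E_j=\E_{U\sim_\sigma S}E_{j,U}$, where $E_{j,U}$ is a contraction acting only on $U$. It commutes with $N_\chi^{S\setminus U}$, so
\[ |\ip{E_{j,U}w}v|\le\|(2K)^{N_\chi^S}w\|\,\|(2K)^{-N_\chi^{S\setminus U}}v\|. \]
By \eqref{eq:restr} and $\sigma+(2K)^{-2}\le K^{-2}$, the last factor has mean square at most $\|K^{-N_\chi^S}v\|^2$. Item 2 follows by duality.
\end{proof}

Next we project onto the enlarged clusters. On the $i$th alphabet, for $i=1,2,3$, let
\[ Y_{i,j}=\sum_{\chi\in A_j^+}\Pi^S_{\chi,k_i}, \]
and let $Z_{i,j}$ project onto the eigenspaces of $Y_{i,j}$ with eigenvalue at least $e^{-2k_i}$. Let $V_{i,j}$ be the inverse of $Y_{i,j}$ on those eigenspaces, and zero on the others. Since $\Pi^S_{\chi,k_i}\le Y_{i,j}$ for $\chi\in A_j^+$, we have
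\begin{gather}
\|(I-Z_{i,j})\Pi^S_{\chi,k_i}\|\le e^{-k_i}\qquad(\chi\in A_j^+),\label{eq:Z1}\\
Z_{i,j}=\sum_{\chi\in A_j^+}\Pi^S_{\chi,k_i}V_{i,j},\qquad\|V_{i,j}\|\le e^{2k_i}.\label{eq:Z2}
\end{gather}
Define
\begin{align*}
f_j&=\E_S[E_jZ_{1,j}f],&g_j&=\E_S[Z_{2,j}g],&h_j&=\E_S[Z_{3,j}h],\\
a_j&=\E_S\|Z_{1,j}f\|^2,&b_j&=\E_S\|Z_{2,j}g\|^2,&c_j&=\E_S\|Z_{3,j}h\|^2.
\end{align*}
The operators $E_jZ_{1,j}$, $Z_{2,j}$ and $Z_{3,j}$ are contractions on $L^2$. By \eqref{eq:Z2} and Lemma~\ref{lem:povm}(2), their $L^2\to L^q$ norms on the coordinates in $S$ are at most $e^{O(k_1)}$, $e^{O(k_2)}$ and $e^{O(k_3)}$, respectively. Since $f,g,h$ are $1$-bounded, the pieces $f_j,g_j,h_j$ are $(t,e^{O(\ell)})$-locally bounded with masses at most $a_j,b_j,c_j$. Also $\|g_j\|_{q_0}\le e^{O(k_2)}$. Proposition~\ref{prop:BL} gives
\begin{equation}\label{eq:piece}
|\Lambda(f_j,g_j,h_j)|\le e^{O(\eta\ell)}a_j^{\bar s_1}b_j^{\bar s_2}c_j^{\bar s_3}.
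\end{equation}

\subsection{Bounding the Masses}

\begin{lemma}\label{lem:mass}
Each of $\sum_ja_j$, $\sum_jb_j$ and $\sum_jc_j$ is at most $e^{2\eta k}$. Moreover, for every $j$,
\[ a_j\le e^{O(\eta\ell)}\|e^{-\eta^3tN_{\chi_j}/4}f\|^2+2e^{-k_4/10}. \]
\end{lemma}
\begin{proof}
Let $S$ be good, and let $j\ne j'$ have the same color. By \eqref{eq:Z2} and Lemma~\ref{lem:geom},
\[ \|Z_{i,j}Z_{i,j'}\|\le e^{O(k_3)-\Omega(k_4)}\le e^{-k}. \]
The sum of the projections $Z_{i,j}$ over one color has the same norm as the block matrix $(Z_{i,j}Z_{i,j'})_{j,j'}$. By the row sums, this norm is at most $2$. So each total mass is at most $2(1+ke^{\eta k})+e^{k-k_4/10}$, which is at most $e^{2\eta k}$ for large $\ell$.

Let $d=200k_4/\eta^2$. For good $S$, \eqref{eq:Z2} and Lemma~\ref{lem:geom} give
\[ \|(I-\Pi^S_{\chi_j,d})Z_{1,j}\|\le e^{O(k_1)}2^{-d}e^{96k_4/\eta^2}\le e^{-k_4}. \]
Hence $a_j\le2\,\E_S\|\Pi^S_{\chi_j,d}f\|^2+2e^{-k_4/10}$. Finally $\eta^3d=O(\eta\ell)$, and by \eqref{eq:restr},
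\[ \E_S\Pi^S_{\chi_j,d}\le e^{\eta^3d}\,\E_Se^{-\eta^3N^S_{\chi_j}}\le e^{\eta^3d}e^{-\eta^3tN_{\chi_j}/2}.\qedhere \]
\end{proof}

\subsection{Splitting the Correlation}

\begin{lemma}\label{lem:split}
We have $\big|\Lambda(f,g,h)-\sum_j\Lambda(f_j,g_j,h_j)\big|\le O(e^{-2\ell})$.
\end{lemma}
\begin{proof}
\emph{Replacing $f$.} For good $S$, every $j$ and every $\chi\in\Xi$, we claim that
\[ \|(I-Z_{1,j})E_j\Pi^S_{\chi,k}\|\le e^{-4k}. \]
If $\chi\notin A_j^+$, this follows from Lemma~\ref{lem:povm}(1). If $\chi\in A_j^+$, insert $\Pi^S_{\chi,k_1}+(I-\Pi^S_{\chi,k_1})$ to the left of $E_j$. Then \eqref{eq:Z1} and Lemma~\ref{lem:povm}(2) give the bound $e^{-k_1}+K^{-k_1}(2K)^k$, which suffices.

We have $F_\chi=\Pi^S_{\chi,k}F_\chi$ and $\sum_jE_j=I$. Therefore
\[ \sum_\chi\Big|\Big\langle f-\sum_jf_j,F_\chi\Big\rangle\Big|\le\sum_{\chi,j}\E_S\|(I-Z_{1,j})E_jF_\chi\|\le e^{2k}(e^{-4k}+e^{-k_4/10})\le2e^{-2\ell}. \]
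Cauchy--Schwarz and $\sum_jE_j=I$ also give $\|\sum_jE_jv_j\|^2\le\sum_j\|v_j\|^2$ for any vectors $v_j$. So by Lemma~\ref{lem:mass}, $\|\sum_jf_j\|\le e^{\eta k}\le e^\ell$. The error term of Corollary~\ref{cor:decomp} thus contributes at most $(1+e^\ell)e^{-3\ell}$, and we get
\[ \Lambda(f,g,h)=\sum_j\Lambda(f_j,g,h)+O(e^{-2\ell}). \]

\emph{Replacing $g$ and $h$.} By \eqref{eq:Z2},
\[ f_j=\sum_{\chi\in A_j^+}f_{j,\chi},\qquad f_{j,\chi}=\E_S[E_j\Pi^S_{\chi,k_1}V_{1,j}f]. \]
By Lemma~\ref{lem:povm}(2) and \eqref{eq:restr}, every $w$ satisfies
\[ |\ip{f_{j,\chi}}w|\le e^{O(k_1)}\E_S\|e^{-N_\chi^S}w\|\le e^{O(k_1)}\|e^{-tN_\chi/4}w\|. \]
That is, $\|e^{tN_\chi/4}f_{j,\chi}\|\le e^{O(k_1)}$.

Let $c'=c_0/4$. By \eqref{eq:restr} again,
\[ \E_S(I-\Pi^S_{\chi,k_2})\le e^{-c'k_2}\,\E_Se^{c'N_\chi^S}\le e^{-c'k_2}e^{2c'tN_\chi}. \]
Together with \eqref{eq:Z1}, this shows that for $\chi\in A_j^+$ and every unit vector $w$,
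\[ \E_S\|(I-Z_{2,j})e^{-c'tN_\chi}w\|\le e^{-k_2}+e^{-c'k_2/2}. \]
By duality, $\|e^{-c'tN_\chi}(g-g_j)\|\le e^{-\Omega(k_2)}$. In the same way, $\|e^{-c'tN_\chi}(h-h_j)\|\le e^{-\Omega(k_3)}$. Lemma~\ref{lem:local} with $\tau=t/4$ now gives
\[ |\Lambda(f_{j,\chi},g-g_j,h)|\le e^{O(k_1)-\Omega(k_2)},\qquad|\Lambda(f_{j,\chi},g_j,h-h_j)|\le e^{O(k_2)-\Omega(k_3)}. \]
Both are at most $e^{-4k}$, and there are at most $e^{2k}$ pairs $(j,\chi)$.
\end{proof}

\subsection{Completing the Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
Let $\bar\gamma=\bar s_1+\bar s_2+\bar s_3-1=(\gamma-\eta)/(1+\eta)>0$. The numbers $\bar s_1-\bar\gamma,\bar s_2,\bar s_3$ are positive and sum to $1$. By Lemma~\ref{lem:split}, \eqref{eq:piece}, H\"older's inequality and Lemma~\ref{lem:mass},
\[ \tfrac12e^{-\ell}\le e^{O(\eta\ell)}\sum_ja_j^{\bar s_1}b_j^{\bar s_2}c_j^{\bar s_3}\le e^{O(\eta\ell)}(\max_ja_j)^{\bar\gamma}. \]
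So some $a_j$ is at least $e^{-(2\kappa+O(\eta))\ell}$. For small $\eta$ this is at least $e^{-3\kappa\ell}$, which exceeds $4e^{-k_4/10}$ by the choice of $k_4$. The second part of Lemma~\ref{lem:mass} now gives \eqref{eq:goal}, because $\eta^3t=\Omega(\eta^6)$. The theorem follows by rescaling $\eta$, since $\|\rho^{N_\chi}f\|=\|T_\rho(f\overline{\chi_\Sigma})\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\tau$ and a maximizing $\chi$ from Theorem~\ref{thm:noise}. Then
\[ \|\Pi_{\chi,d}f\|\ge\eps^{\kappa+\eta}-(1-\tau)^d\ge\tfrac12\eps^{\kappa+\eta} \]
for some $d=O(\tau^{-1}\log(2/\eps))$. Let $L=\overline{\chi_\Sigma}\cdot\Pi_{\chi,d}f/\|\Pi_{\chi,d}f\|$.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}: Matching Examples}

For unimodular $P$, the supremum of $|\ip f{LP}|$ over $L$ is $\|\Pi_{P,d}f\|$. In this section constants may depend on $\mu$.

\subsection{The Exponent}\label{sec:lowerexp}

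Fix $\gamma'\in(\gamma,1)$ with $2\gamma'\kappa'<1$.

\paragraph{The selectors.} Let $\mathcal C$ be the convex cone of vectors $(e_0,e_1,e_2,e_3)$ generated by
\[ \big(\KL(\nu\|\mu),\KL(\nu_1\|\mu_1),\KL(\nu_2\|\mu_2),\KL(\nu_3\|\mu_3)\big), \]
where $\nu$ ranges over distributions on $\supp(\mu)$. By \eqref{eq:ent}, the infimum over $\mathcal C$ of $e_0+\sum_is_i(1-e_i)$ is $\sum_is_i$ if $s\in\BL(\mu)$, and $-\infty$ otherwise. Its maximum over $s\in[0,\frac12]^3$ is therefore $1+\gamma$. By the minimax theorem, some vector in $\mathcal C$ satisfies
\begin{equation}\label{eq:minimax}
e_0+\frac12\sum_{i=1}^3\max\{1-e_i,0\}<1+\gamma'.
\end{equation}
Write it as a combination of the vectors of $\nu^1,\dots,\nu^r$ with weights $w_1,\dots,w_r>0$.

Let $M$ be a large integer. Take $r$ groups of coordinates, where group $a$ has size $\lfloor w_a\log M\rfloor$, and let $n_0$ be their total size. On group $a$, fix an empirical distribution on $\supp(\mu)$ that tends to $\nu^a$ as $M\to\infty$. Let $U_i$ be the set of strings over the $i$th alphabet that have the corresponding marginal empirical distribution on every group. By Stirling's formula,
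\[ \Pr[U_i]=M^{-e_i+o(1)},\qquad\Pr[U_1\times U_2\times U_3]\ge M^{-e_0-o(1)}. \]
Let $\phi_i=\min\{1,(M\Pr[U_i])^{-1/2}\}\cdot1_{U_i}$. By \eqref{eq:minimax}, for large $M$,
\[ 0\le\phi_i\le1,\qquad\|\phi_i\|_2^2\le1/M,\qquad M\Lambda(\phi_1,\phi_2,\phi_3)\ge3M^{-\gamma'}. \]

\paragraph{Attaching characters.} Let $\chi\in\cG$ be non-constant. By pairwise connectivity, all three of its components are non-constant. Take $M$ disjoint blocks of $n_0+m$ coordinates. Let $X_j=\phi_1\otimes\chi_\Sigma^{\otimes m}$ on block $j$, and let $\tilde f=\sum_jX_j$. Define $\tilde g$ and $\tilde h$ in the same way from $\phi_2,\chi_\Gamma$ and from $\phi_3,\chi_\Phi$.

We let $m\to\infty$ with $M$ and $d$ fixed. The means of all summands tend to $0$, so
\[ \Lambda(\tilde f,\tilde g,\tilde h)\to M\Lambda(\phi_1,\phi_2,\phi_3). \]
Let $q=2\lceil10\log_2M\rceil$ and expand $\E|\tilde f|^q$. Terms in which some block appears exactly once tend to $0$. Each partition of $[q]$ without singletons contributes at most $1$, because $|X_j|\le1$ and $\E|X_j|^2\le1/M$. So $\|\tilde f\|_q\le q$ for large $m$.

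Put $B=2q$ and $f=B^{-1}\tilde f\cdot1_{|\tilde f|\le B}$, and define $g,h$ likewise. These functions are $1$-bounded, and $\|f-\tilde f/B\|_3\le2^{-q/3}\le M^{-6}$. Hence for large $M$ and $m$,
\[ |\Lambda(f,g,h)|\ge M^{-\gamma'}B^{-3}. \]

\paragraph{No better correlation.} Each $X_j$ is a function of degree at most $n_0$ times a unimodular product function $P^j$. For $j\ne j'$ we have $D(P^j,P^{j'})=\Omega(m)$. So any $P$ has $D(P,P^j)=\Omega(m)$ for all but at most one $j$. By Lemma~\ref{lem:geom}, $\|\Pi_{P,d}\tilde f\|\le M^{-1/2}+o(1)$ as $m\to\infty$, uniformly in $P$. Thus $\|\Pi_{P,d}f\|\le M^{-1/2}$ for all $P$, once $m$ is large.

Take $M=\lceil\eps^{-2\kappa'}\rceil$. Then $M^{-1/2}\le\eps^{\kappa'}$, and $M^{-\gamma'}B^{-3}\ge\eps$ for small $\eps$. This proves item 1. \qed

\begin{remark}
Suppose that $\kappa>1$, that is, $\gamma<\frac12$, and fix $\tau>0$. Since $e_0\ge e_2,e_3$, \eqref{eq:minimax} forces $e_1>1-2\gamma'$. Lemma~\ref{lem:pair}, applied to a noisy pair, gives $p=p(\mu,\tau)<2$ with
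\[ \|T_{1-\tau}(X_j\bar P)\|_2\le\|\phi_1\|_p\le M^{-1/2}\Pr[U_1]^{1/p-1/2}. \]
As above, only one $j$ matters for each $P$. So $\|T_{1-\tau}(f\bar P)\|_2\le M^{-1/2-\beta}$ for all $P$, where $\beta>0$ stays bounded away from $0$ as $\gamma'\to\gamma$. This is smaller than $|\Lambda(f,g,h)|^\kappa$ when $\gamma'$ is close to $\gamma$ and $M$ is large. Hence Theorem~\ref{thm:noise} fails with $\eta=0$.
\end{remark}

\subsection{The Degree}

We use a quadratic example, in the spirit of the one in \cite{BKLM}. Choose real functions $\phi(x)$ and $\psi(y)$ with mean $0$, variance $1$ and $\lambda=\E[\phi\psi]>0$. On $2m$ coordinates, let
\[ X=\frac1{\sqrt m}\sum_{j=1}^m\phi(x_{2j-1})\phi(x_{2j}),\qquad f_0=\sin X, \]
and define $g_0$ from $\psi$ in the same way. By the central limit theorem, $\E[f_0g_0]\to e^{-1}\sinh(\lambda^2)>\lambda^2/3$.

We claim that $|\ip{f_0}P|=O(m^{-1/2})$ for every unimodular product function $P$. Let $D_j=\Var P_{2j-1}+\Var P_{2j}$ and $D=\sum_jD_j$. Write $\ip{e^{\pm\mathrm iX}}P=\prod_j\beta_j^\pm$, with one factor for each pair of coordinates. Since $|\ip\phi{P_{2j-1}}\ip\phi{P_{2j}}|\le D_j/2$, Taylor expansion gives, for $m\ge4$,
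\[ |\beta_j^\pm|\le1-D_j/4+O(1/m),\qquad|\beta_j^+-\beta_j^-|\le D_j/\sqrt m+O(m^{-3/2}). \]
Telescoping the difference of the two products bounds $|\ip{f_0}P|$ by $O((D+1)e^{-D/4}/\sqrt m)$. This proves the claim.

Let $k=\lfloor\log(1/\eps)/\log(3/\lambda^2)\rfloor$, and take $f=f_0^{\otimes k}$, $g=g_0^{\otimes k}$ and $h=1$. Then \eqref{eq:main} holds for large $m$. A set of fewer than $k$ coordinates misses one of the $k$ blocks. So $\|\Pi_{P,k-1}f\|^2=O(k/m)$ for every $P$. Letting $m\to\infty$ proves item 2. \qed

\section{Applications: Proof of Theorem~\ref{thm:examples}}

Apply \eqref{eq:ent} to $\nu=(1+\delta\phi)\mu$, where $\phi$ is real with $\E_\mu\phi=0$, and let $\delta\to0$. This shows that every $s\in\BL(\mu)$ satisfies
\begin{equation}\label{eq:second}
s_1\|\E[\phi\mid x]\|^2+s_2\|\E[\phi\mid y]\|^2+s_3\|\E[\phi\mid z]\|^2\le\|\phi\|^2.
\end{equation}

\paragraph{Exponent one.} If two of the variables are independent, then Cauchy--Schwarz gives $(\frac12,\frac12,\frac12)\in\BL(\mu)$. For permutations, the same follows from the inequality of Carlen, Lieb and Loss \cite{CLL06}: the permanent of an $N\times N$ matrix has absolute value at most $N!/N^{N/2}$ times the product of the Euclidean norms of its columns.

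\paragraph{Restricted 3-APs.} Take $\phi=\cos(2\pi y/p)$ in \eqref{eq:second}. This gives $s_2+(s_1+s_3)\cos^2(\pi/p)\le1$. Since $s_1+s_3\le1$, we get $\gamma\le\sin^2(\pi/p)\le\pi^2/p^2$.

\paragraph{All exponents occur.} Let $1/\sqrt3\le\rho<1$. Let $x\in\{\pm1\}$ be uniform. Given $x$, let $y,z\in\{\pm1\}$ be independent with mean $\rho x$. Put $\gamma_\rho=(1-\rho^2)/(1+\rho^2)\le\frac12$.

On a uniform bit, the Bonami inequality \cite{O14} says that $\|T_\rho w\|_q\le\|w\|_2$ for $q=1+\rho^{-2}$. Since $1-2/q=\gamma_\rho$, H\"older's inequality shows that $(\gamma_\rho,\frac12,\frac12)$ lies in the Brascamp--Lieb region. Conversely, \eqref{eq:second} with $\phi=(1-\rho^2)x+\rho(y+z)$ reads
\[ (1+\rho^2)^2s_1-4\rho^2(1-s_2-s_3)\le1-\rho^4. \]
As $4\rho^2\le(1+\rho^2)^2$ and $s_2+s_3\le1$, this gives $s_1+s_2+s_3-1\le\gamma_\rho$.

Let $\mu$ be the product of this distribution with the uniform distribution on the solutions of $x'+y'+z'=0$ in $\mathbb F_2$. It is pairwise-connected, has alphabets of size $4$, and admits an Abelian embedding. The region of a product is the intersection of the two regions, and the second region contains $[0,\frac12]^3$. Hence
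\[ \kappa(\mu)=\frac{1+\rho^2}{2(1-\rho^2)}, \]
which takes every value in $[1,\infty)$. \qed

{\small
\begin{thebibliography}{BKLM26}

\bibitem[AG76]{AG76} R. Ahlswede and P. G\'acs. Spreading of sets in product spaces and hypercontraction of the Markov operator. \emph{Annals of Probability}, 4:925--939, 1976.

\bibitem[AP90]{AP90} B. Awerbuch and D. Peleg. Sparse partitions. In \emph{FOCS}, 1990.

\bibitem[BHN26]{BHN26} Z. Bao, J. Helsen and T. Nguyen. Fully tolerant product state testing and closest product state learning. arXiv:2610.01979, 2026.

\bibitem[BJW26]{BJW26} J. Beckey, F. G. Jeronimo and P. Wu. An optimal analysis of the product test. arXiv:2607.21477, 2026.

\bibitem[BKLM24]{BKLM} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer. On approximability of satisfiable $k$-CSPs: VI. arXiv preprint, November 2024.

\bibitem[BKLM26]{BKLM26} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer. A counting lemma for somewhat restricted 3-APs. arXiv:2608.17365, 2026.

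\bibitem[BKM22]{BKM1} A. Bhangale, S. Khot and D. Minzer. On approximability of satisfiable $k$-CSPs: I. In \emph{STOC}, 2022.

\bibitem[BKM23a]{BKM2} A. Bhangale, S. Khot and D. Minzer. On approximability of satisfiable $k$-CSPs: II. In \emph{STOC}, 2023.

\bibitem[BKM23b]{BKM3} A. Bhangale, S. Khot and D. Minzer. On approximability of satisfiable $k$-CSPs: III. In \emph{STOC}, 2023.

\bibitem[BKM24]{BKM4} A. Bhangale, S. Khot and D. Minzer. On approximability of satisfiable $k$-CSPs: IV. In \emph{STOC}, 2024.

\bibitem[BM11]{BM11} A. Bogdanov and E. Mossel. On extracting common random bits from correlated sources. \emph{IEEE Transactions on Information Theory}, 57, 2011. arXiv:1007.2315.

\bibitem[CC09]{CC09} E. A. Carlen and D. Cordero-Erausquin. Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities. \emph{Geometric and Functional Analysis}, 19, 2009. arXiv:0710.0870.

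\bibitem[CLL06]{CLL06} E. Carlen, E. H. Lieb and M. Loss. An inequality of Hadamard type for permanents. \emph{Methods and Applications of Analysis}, 13, 2006. arXiv:math/0508096.

\bibitem[Gow10]{Gow10} W. T. Gowers. Decompositions, approximate structure, transference, and the Hahn--Banach theorem. \emph{Bulletin of the London Mathematical Society}, 42, 2010.

\bibitem[HM13]{HM13} A. W. Harrow and A. Montanaro. Testing product states, quantum Merlin--Arthur games and tensor optimization. \emph{Journal of the ACM}, 60, 2013. arXiv:1001.0017.

\bibitem[LCCV16]{LCCV16} J. Liu, T. A. Courtade, P. Cuff and S. Verd\'u. Smoothing Brascamp--Lieb inequalities and strong converses for common randomness generation. arXiv:1602.02216, 2016.

\bibitem[Min26]{Min26} D. Minzer. The lens of Abelian embeddings. arXiv:2602.22183, 2026.

\bibitem[Mos10]{Mos10} E. Mossel. Gaussian bounds for noise correlation of functions. \emph{Geometric and Functional Analysis}, 19, 2010.

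\bibitem[O'D14]{O14} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[Pis81]{Pis81} G. Pisier. Remarques sur un r\'esultat non publi\'e de B. Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle}, \'Ecole Polytechnique, 1980--1981.

\end{thebibliography}}

\end{document}
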